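\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\Cv}{\mathbb{C}_v}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\PCv}{\mathbb{P}^1(\Cv)}
\newcommand{\PB}{\mathbb{P}^1_{\mathrm{an}}}
\newcommand{\DB}{D_{\mathrm{an}}}
\newcommand{\Db}{\overline{D}}
\newcommand{\DbB}{\overline{D}_{\mathrm{an}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ff}{\mathbf{f}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

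\title[Density of J-stability]{Density of J-stability in non-archimedean dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Cv$ be an algebraically closed, complete non-archimedean field of characteristic zero and arbitrary residue characteristic. We prove that every analytic family of rational functions over $\Cv$ has a dense open set of parameters near which the dynamics on the Berkovich Julia set is constant up to isometric conjugacy. Our stability criterion is implied by the bounded contraction condition of Benedetto and Lee, which in general does not hold on a dense set.
\end{abstract}

\maketitle

\section{Introduction}

The symbols below have the same meaning in every section.

\begin{tabbing}
\hspace{5mm} \= \hspace{20mm} \= \kill
\> $\Cv$ \> a complete, algebraically closed, nontrivially valued\\
\> \> non-archimedean field of characteristic zero.\\
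\> $\cO$, $p$ \> its ring of integers and its residue characteristic $p\geq 0$.\\
\> $\PB$ \> the Berkovich projective line over $\Cv$.\\
\> $\|\cdot,\cdot\|$ \> the spherical kernel, which extends the chordal metric to $\PB$.\\
\> $\Rat_d(\Cv)$ \> the space of rational functions of degree $d\geq 2$.
\end{tabbing}

An \emph{analytic family} is a map $t\mapsto f_t$ from an open set $\Lambda\subseteq\Cv^m$ to $\Rat_d(\Cv)$ whose coefficients are locally given by convergent power series. The space $\Rat_d(\Cv)$ is covered by such families. We write $\cJ_f\subseteq\PB$ for the Berkovich Julia set of $f$, and $\cJ_t$ for that of $f_t$. Critical points are always of type~I.

\begin{definition}\label{def:stable}
The family is \emph{$J$-stable} at $s\in\Lambda$ if there are a neighborhood $W$ of $s$ and homeomorphisms $h_t:\cJ_s\to\cJ_t$ for $t\in W$, with $h_s$ the identity, such that for all $\zeta,\xi\in\cJ_s$,
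\begin{enumerate}
\item $h_t(f_s(\zeta))=f_t(h_t(\zeta))$,
\item $\|h_t(\zeta),h_t(\xi)\|=\|\zeta,\xi\|$, and
\item $t\mapsto h_t(\zeta)$ is continuous on $W$.
\end{enumerate}
\end{definition}

Over $\mathbb{C}$, maps that expand on their Julia sets are $J$-stable. Moreover, Ma\~n\'e, Sad, and Sullivan \cite{MSS} and Lyubich \cite{Ly} proved that $J$-stable parameters are dense in every holomorphic family. Lee \cite{Lee} found a non-archimedean version of the first statement. Benedetto and Lee \cite[Theorem~1.1]{BL} then weakened expansion to \emph{bounded contraction},
\begin{equation}\label{eq:bc}
\inf\big\{(f^n)^{\natural}(\zeta) \,\big|\, \zeta\in\cJ_f,\ n\geq 1\big\}>0,
\end{equation}
where $\natural$ denotes the spherical derivative. Under \eqref{eq:bc}, they conjugate $f$ to each nearby $g$ on $\cJ_f$ and on a neighborhood of its type~I points. Their conjugacy is a homeomorphism of $\PB$, is isometric on $\PCv$, and is jointly continuous in $(g,\zeta)$.

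In other work, T.~Silverman \cite{Sil} proved a $\lambda$-lemma and characterized analytic motion of Julia sets in one-parameter families, assuming that type~I repelling points are dense in the Julia set. Roy \cite{Roy} studies the continuity of the Julia set, as a set, over Berkovich parameter spaces. Kiwi and Nie \cite{KN} use passive critical points to conjugate tame polynomials on their basins of infinity. Benedetto and DeMarco have lectured on critical points and $J$-stability \cite{BD}. We have not seen the statements of their results, which may overlap with Theorems~\ref{MAIN}(b) and~\ref{TAME}(a) below.

Our main result is the analogue of the complex density theorem, in every residue characteristic. As far as we know, it is new. Call $x\in\PCv$ \emph{safe} for $f$ if its orbit stays a positive distance from the Julia set, that is, if
\[ \inf\big\{\|f^n(x),\zeta\| \,\big|\, n\geq 0,\ \zeta\in\cJ_f\big\}>0. \]

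\begin{theorem}\label{MAIN}
Let $\{f_t\}_{t\in\Lambda}$ be an analytic family of degree $d\geq 2$.
\begin{enumerate}
\item The parameters at which the family is $J$-stable form a dense open subset of $\Lambda$. In particular, $J$-stable maps are open and dense in $\Rat_d(\Cv)$.
\item The family is $J$-stable at $s$ if $\cJ_s$ contains no critical point and every type~I Fatou point of $f_s$ is safe. This hypothesis holds in each of the following cases:
\begin{itemize}
\item $f_s$ has bounded contraction;
\item $f_s$ has no Julia critical points and no wandering domains;
\item $\Cv=\Cp$, and $f_s\in\overline{\mathbb{Q}}_p(z)$ has no Julia critical points.
\end{itemize}
\end{enumerate}
\end{theorem}

Part~(a) cannot be deduced from \cite{BL}, because \eqref{eq:bc} fails on a nonempty open subset of $\Rat_{p+1}(\Cp)$ (Example~\ref{ex1}). Definition~\ref{def:stable} asks for less than the conclusion of \cite{BL}: it requires neither an extension to $\PB$ nor joint continuity in the Gel'fand topology. This loss is unavoidable, since both properties fail for a map covered by part~(b) (Example~\ref{ex2}). Both are recovered when wild ramification is excluded.

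\begin{theorem}\label{TAME}
Suppose that $p=0$ or $p>d$.
\begin{enumerate}
\item A map $f\in\Rat_d(\Cv)$ has bounded contraction if and only if $\cJ_f$ contains no critical point. Thus the full conclusion of \cite[Theorem~1.1]{BL} holds for every map without Julia critical points.
\item In any analytic family, for $s$ in a dense open subset of $\Lambda$, the conjugacies $h_t$ can be chosen to extend to homeomorphisms of $\PB$ that are isometric on $\PCv$, such that $(t,\zeta)\mapsto h_t(\zeta)$ is continuous and $t\mapsto h_t(x)$ is analytic for every $x\in\PCv$.
\end{enumerate}
\end{theorem}

We do not prove that maps without Julia critical points are dense; compare the conjecture in \cite[Section~1]{KN}. Our criterion instead allows Julia critical points, provided that they are passive.

Deducing density from the passivity of finitely many points is the classical complex strategy. The difficulty here is that when $0<p\leq d$, preimages need not continue analytically over a parameter disk, even if they never collide. We therefore match preimages by counting them in disks. To control these counts, we follow the zeros of certain higher-order analogues of $f'$ in addition to the critical points. These zeros are an elementary substitute for Temkin's radializing skeleta \cite{Tem}.

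Section~\ref{sec:prelim} collects background, and Section~\ref{sec:passive} states the stability criterion. Sections~\ref{sec:basic} and~\ref{sec:tech} contain the lemmas needed to prove it. Theorems~\ref{MAIN} and~\ref{TAME} are proved in Sections~\ref{sec:main} and~\ref{sec:tame}, and the examples are in Section~\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

We write $D(a,r)$ and $\Db(a,r)$ for open and closed disks in $\Cv$, and $\DB(a,r)$ and $\DbB(a,r)$ for the corresponding Berkovich disks, whose boundary point is $\zeta(a,r)$. For a polynomial $P$, put $P^{[i]}:=P^{(i)}/i!$, so that $\|P\|_{\zeta(a,r)}=\max_i|P^{[i]}(a)|r^i$.

\subsection{The Berkovich line and its dynamics}
See \cite{BR} or \cite{Ben19} for the facts in this subsection. The functions $\zeta\mapsto\|z-a\|_\zeta$, for $a\in\cO$, separate the points of the compact space $\DbB(0,1)$ and define its topology. On this space,
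\begin{equation}\label{eq:kernel}
\|\zeta,\xi\|=\inf_{a\in\cO}\max\{\|z-a\|_\zeta,\|z-a\|_\xi\},
\qquad \diam(\zeta)=\|\zeta,\zeta\|.
\end{equation}
If $\zeta$ and $f(\zeta)$ lie in $\DbB(0,1)$, then $f^\natural(\zeta)$ equals $|f'(\zeta)|$ when $\zeta$ is of type~I, and $\diam(f(\zeta))/\diam(\zeta)$ otherwise. A M\"obius transformation changes the kernel by a bounded factor, so safety and bounded contraction do not depend on the coordinate. Every $f\in\Rat_d(\Cv)$ has the following properties.
\begin{itemize}
\item[(F1)] It is an open map of $\PB$, and it sends each open disk onto an open disk or onto $\PB$.
\item[(F2)] The set $\cJ_f$ is compact and totally invariant. If $f$ has good reduction in some coordinate, then $\cJ_f$ is the Gauss point of that coordinate. Otherwise it is infinite.
\item[(F3)] A closed set $Y$ with $f^{-1}(Y)\subseteq Y$ either contains $\cJ_f$ or consists of at most two type~I points.
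\end{itemize}

\subsection{Power series on polydisks}
After an affine change of parameter, we identify a small closed polydisk $W\subseteq\Lambda$ with $\cO^m$. Let $\cA$ be the Tate algebra of power series converging on $W$; see \cite[Chapter~5]{BGR}. The largest absolute value of a coefficient of $u\in\cA$ is $\|u\|_W:=\max_{t\in W}|u(t)|$. The \emph{reduction} of $u\neq 0$ is the polynomial over the residue field obtained after scaling $u$ to have norm~$1$.
\begin{itemize}
\item[(A1)] We have $|u(t)-u(s)|\leq\|u\|_W|t-s|$.
\item[(A2)] A nonzero $u$ has no zero in $W$ if and only if its reduction is constant. In that case $u$ is a unit and $|u|$ is constant on $W$.
\item[(A3)] If $u\neq0$ has a zero and $A_1,\dots,A_k\in\cA$ have none, then $\sum_{i=1}^kA_iu^i$ has a zero, and its norm is $\max_i\|A_i\|_W\|u\|_W^i$.
\end{itemize}
Property (A3) follows from (A2), since the reductions of the summands have distinct positive degrees and so cannot cancel.

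\section{Passive sections}\label{sec:passive}

We work near the parameter $0$ and write $f=f_0$. If $\cJ_0$ is a single point, then all nearby maps have good reduction in the same coordinate. In that case \eqref{eq:bc} holds, and the identity serves as $h_t$ in all of our statements. We therefore assume that $\cJ_0$ is infinite.

Let $B:=\PCv\smallsetminus\cO$. As in the proof of \cite[Lemma~4.1]{BL}, move a nonrepelling fixed point to $\infty$ by an element of $\PGL(2,\cO)$, and then conjugate by a suitable map $z\mapsto z/\beta$, so that $f(B)\subseteq B$. The condition $f_t(B)\subseteq B$ says that
\begin{equation}\label{eq:normal}
\begin{gathered}
f_t=F_t/G_t \text{ with } F_t,G_t\in\cO[z],\quad F_t \text{ is monic of degree } d,\\
\text{and the $z^d$-coefficient of $G_t$ has absolute value less than $1$.}
\end{gathered}
\end{equation}
It therefore holds for all $t$ near $0$, and it gives $\cJ_t\subseteq\DbB(0,1)$. Until Section~\ref{sec:tame}, we use only \eqref{eq:normal}, and not that $\infty$ is fixed. We write $F=F_0$ and $G=G_0$. Since these are coprime, $\max\{|F|,|G|\}$ has a positive lower bound on $\cO$.

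Let $\DbB(a_*,R_*)$ be the smallest closed disk containing $\cJ_0$, and let $D_\infty$ be its complement. The \emph{gaps} are $D_\infty$ and, for each Fatou point $x\in\Db(a_*,R_*)$, the largest disk $\DB(x,r)$ missing $\cJ_0$. They are pairwise disjoint and cover the type~I Fatou points. Such a point is safe exactly when the radii of the gaps other than $D_\infty$ that its orbit visits have a positive lower bound.

\begin{lemma}\label{lem:gaps}
The map $f$ sends each gap into a gap, and $f(D_\infty)\subseteq D_\infty$. Every open set meeting $\cJ_0$ contains a type~I point whose orbit enters $B$. Infinitely many gaps are eventually mapped into $D_\infty$.
\end{lemma}

\begin{proof}
Every open disk missing $\cJ_0$ lies in a gap, so the first sentence follows from (F1) and $f(B)\subseteq B$. If all type~I points of an open set have orbits in $\cO$, then by density its iterates lie in $\DbB(0,1)$, so it misses $\cJ_0$. Consequently $\cJ_0$ lies in the closure of the union of the gaps eventually mapped into $D_\infty$. Each gap has one boundary point and $\cJ_0$ is infinite, so there are infinitely many such gaps.
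\end{proof}

\begin{definition}
A \emph{section} is an analytic map $u$ from a neighborhood of $0$ to $\PCv$. Its image under the family is the section $\ff u(t):=f_t(u(t))$. We call $u$ \emph{passive} if $\{\ff^nu\}_{n\geq0}$ is equicontinuous at $0$ for the chordal metric.
\end{definition}

Suppose that $u$ and the coefficients of $f_t$ lie in $\cA$. Then $\ff^nu$ is a quotient of two elements of $\cA$ with no common zero. By (A2), it belongs to $\cA$ whenever it omits $\infty$. In particular, by (A1),
\begin{equation}\label{eq:montel}
\text{if $\ff^nu(W)\subseteq\cO$ for all $n$, then $u$ is passive at each point of $W$.}
\end{equation}
This is a simple case of Hsia's version of Montel's theorem \cite{Hs}.

\begin{lemma}\label{lem:trap}
Given finitely many safe points, let $E$ be the set of type~I points lying in $D_\infty$ or in a gap visited by one of their orbits.
\begin{enumerate}
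\item There is $0<\eta\leq 1$ such that if $x\in E$ and $\|x,y\|<\eta$, then $x$ and $y$ lie in the same gap.
\item For all $t$ near $0$, we have $f_t(E)\subseteq E$.
\item The constant section at any point of $E$ is passive.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $\eta$ at most $R_*$ and at most the radii of the other gaps involved. Choose $W$ so that $\|f_t(x),f(x)\|<\eta$ for all $t\in W$ and $x\in\cO$. Then for $x\in E$, the points $f_t(x)$ and $f(x)$ lie in the same gap, which proves (b). By induction, $f_t^n(x)$ and $f^n(x)$ lie in the same gap. If this gap is not $D_\infty$, then $t\mapsto f_t^n(x)$ is in $\cA$, with norm at most $1$. Otherwise $t\mapsto 1/(f_t^n(x)-a_*)$ is in $\cA$, with norm at most $1/R_*$. Now (c) follows from (A1).
\end{proof}

For $1\leq i\leq d$, define
\[ Q_{i,t}:=F_t^{[i]}G_t-F_tG_t^{[i]},\qquad Q_i:=Q_{i,0}. \]
These polynomials are nonzero, because $F_t$ is prime to $G_t$ and does not divide $F_t^{[i]}$. The order of vanishing of $Q_{1,t}$ at a point is one less than the local degree of $f_t$ there.

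\begin{definition}
The \emph{marked set} $S=S(f)$ is the finite set consisting of those of the following points that lie in $\cO$: the point $0$; the zeros of $G,Q_1,\dots,Q_d$; and the quotients $F^{[i]}(b)/G^{[i]}(b)$, where $b\in\cO$ is a zero of $G$, $0\leq i\leq d$, and $G^{[i]}(b)\neq0$.
\end{definition}

\begin{theorem}\label{CRIT}
Assume \eqref{eq:normal}, and suppose that
\begin{itemize}
\item[(P1)] each critical point of $f$ is either safe, or equal to $c(0)$ for a passive section $c$ such that the local degree of $f_t$ at $c(t)$ is constant;
\item[(P2)] each point of $S$ is a limit of points $u(0)$ with $u$ a passive section.
\end{itemize}
Then the family, in its original coordinate, is $J$-stable at $0$.
\end{theorem}

\section{Basic Lemmas}\label{sec:basic}

For $y,w\in\cO$ and $0<r\leq1$, set
\[ N_t(y,w,r):=\|F_t-wG_t\|_{\zeta(y,r)},\qquad
\Phi_t(y,r):=\max_{1\leq i\leq d}|Q_{i,t}(y)|r^i. \]
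If $f_t$ has no pole in $\Db(y,r)$, let $R_t(y,r):=\|f_t-f_t(y)\|_{\zeta(y,r)}$, which is the radius of the image of this disk.

\begin{lemma}\label{lem:norms}
Let $y,w\in\cO$.
\begin{enumerate}
\item We have $N_t(y,w,r)\geq r^d$. The function $N_t(y,w,\cdot)$ on $(0,1]$ determines the number of $f_t$-preimages of $w$, with multiplicity, in every open or closed disk about $y$.
\item If $f_t$ has no pole in $\Db(y,r)$, then
\begin{align*}
R_t(y,r)&=\Phi_t(y,r)/|G_t(y)|^2,\\
N_t(y,w,r)&=\max\big\{|F_t(y)-wG_t(y)|,\ |G_t(y)|R_t(y,r)\big\}.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:normal}, the polynomial $F_t-wG_t$ has unit leading coefficient and roots $x_1,\dots,x_d\in\cO$. Hence $N_t(y,w,r)=\prod_j\max\{r,|y-x_j|\}$, which gives (a). The first formula in (b) follows from the identity
\begin{equation}\label{eq:taylor}
f_t(z)-f_t(y)=\frac{1}{G_t(y)G_t(z)}\sum_{i=1}^dQ_{i,t}(y)(z-y)^i.
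\end{equation}
The second follows from $\|f_t-w\|_{\zeta(y,r)}=\max\{|f_t(y)-w|,R_t(y,r)\}$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $c$ be a section such that $b=c(0)\in\cO$ is not a pole of $f$, and such that $f_t$ has constant local degree $k\geq1$ at $c(t)$. There is $\alpha>0$ such that for every small $\epsilon>0$, all $t$ close enough to $0$, and all $y\in\Db(b,\epsilon)$, the following hold.
\begin{enumerate}
\item Writing $f_t(y+x)=\sum_iA_i(t,y)x^i$, we have
\[ |A_i(t,y)|=\alpha\Big|\binom ki\Big|\,|y-c(t)|^{k-i}\quad\text{for }1\leq i\leq k, \]
and $|A_i(t,y)|<\alpha\epsilon^{k-i}$ for $i>k$.
\item $|f_t(y)-f_t(c(t))|=\alpha|y-c(t)|^k$.
\item For $0<r\leq\epsilon$,
\[ R_t(y,r)=\alpha\max_{1\leq i\leq k}\Big|\binom ki\Big|\max\{r,|y-c(t)|\}^{k-i}\,r^i. \]
\end{enumerate}
If $k=1$, then $c(t)$ may be replaced here by any point of $\Db(b,\epsilon)$.
\end{lemma}

\begin{proof}
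Write $f_t(c(t)+x)=f_t(c(t))+\sum_{j\geq k}a_j(t)x^j$. For $t$ near $0$, the number $\alpha:=|a_k(t)|$ is constant, and Cauchy's estimates on a fixed pole-free disk give $|a_j(t)|\leq M^j$ for some $M$. Choose $\epsilon<1/M$ with $M^{k+1}\epsilon<|k!|\alpha$. Then $|a_j(t)|\epsilon^{j-k}<|k!|\alpha$ for all $j>k$. Take $t$ so close to $0$ that $|c(t)-b|\leq\epsilon$. For $i\geq 1$,
\[ A_i(t,y)=\sum_{j\geq\max\{i,k\}}\binom ji a_j(t)\,(y-c(t))^{j-i}. \]
Since $|\binom ki|\geq|k!|$ for $i\leq k$, this proves (a). The other assertions follow from (a).
\end{proof}

\begin{lemma}\label{lem:extend}
A surjective isometry $h:Z\to Z'$ between nonempty subsets of $\cO$ extends to a homeomorphism between their closures in $\PB$, and the extension preserves the spherical kernel.
\end{lemma}

\begin{proof}
Any open disk containing a point $\zeta\in\overline Z$ has a center in $Z$. Hence, for $\zeta\in\overline Z$ and $\xi\in\DbB(0,1)$, the infimum in \eqref{eq:kernel} may be taken over $a\in Z$. Letting $\xi$ range over $\cO$, we see that the continuous map
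\[ \iota:\overline Z\to[0,1]^Z,\qquad \iota(\zeta):=(\|z-x\|_\zeta)_{x\in Z}, \]
is injective. By compactness, it is a homeomorphism onto the closure of $\iota(Z)$. The same holds for $\iota'(\zeta):=(\|z-h(x)\|_\zeta)_{x\in Z}$ on $\overline{Z'}$, and $\iota'\circ h=\iota$ on $Z$. Thus $(\iota')^{-1}\circ\iota$ is the desired extension. It preserves the kernel by the second sentence of this proof.
\end{proof}

\section{Technical Lemmas}\label{sec:tech}

In this section we assume the hypotheses of Theorem~\ref{CRIT}. We make three sets of choices, in order.

First, let $S^*\subseteq S$ consist of the poles and the safe critical points in $\cO$. All of these points are safe. For $b\in S^*$, let $u_b$ be the constant section $b$. For any other critical point $b\in S$, let $u_b$ be the section given by (P1). Fix $0<\epsilon<\min\{1,|\beta|^{-1}\}$ so small that the disks
\[ \Delta_b:=\Db(b,\epsilon),\qquad b\in S, \]
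are disjoint, that $\Delta_b$ lies in a gap for $b\in S^*$, and that Lemma~\ref{lem:local} applies to $\Delta_b$ for $b\notin S^*$. For each $b\in S$ that is neither a pole nor critical, use (P2) to choose a passive section $u_b$ with $|u_b(0)-b|<\epsilon^d$.

Second, any orbit visits only finitely many of the gaps that are eventually mapped into $D_\infty$. By Lemma~\ref{lem:gaps}, we may choose such a gap $D^\circ\neq D_\infty$ that misses the orbit of every $u_b(0)$. Fix a type~I point $z_0\in D^\circ$. It is safe, and its orbit never returns to $D^\circ$. Let $E$ and $\eta$ be given by Lemma~\ref{lem:trap} for $S^*\cup\{f(z_0)\}$, with $\eta$ at most the radius of $D^\circ$. Then $E\cap D^\circ=\varnothing$. Let $\cP$ be the set of those sections
\[ \ff^nu_b\quad(b\in S,\ n\geq0)\qquad\text{and}\qquad \ff^nz_0\quad(n\geq1) \]
whose value at $0$ lies in $\cO$.

Third, fix $\gamma>0$ less than $\eta$, $\epsilon^d$, and $\inf_{\cO}\max\{|F|,|G|\}$. Choose a polydisk $W$ about $0$ so small that Lemmas~\ref{lem:trap}(b) and~\ref{lem:local} apply to all $t\in W$, and so that the following hold.
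\begin{itemize}
\item[(W1)] The coefficients of $F_t$ and $G_t$ lie in $\cA$, and they differ from those of $F$ and $G$ by less than $\gamma$.
\item[(W2)] Every $u\in\cP$ lies in $\cA$, and $\|u-u(0)\|_W<\gamma$.
\item[(W3)] For $t\in W$, we have $|G_t|=|G|$ on $\cO$ outside the disks $\Delta_b$ about poles, $|Q_{i,t}|=|Q_i|$ on $\cO\smallsetminus\bigcup_{b\in S}\Delta_b$, and $\Phi_t(b,r)=\Phi_0(b,r)$ for $b\in S$ and $\epsilon\leq r\leq1$.
\end{itemize}
Passivity allows (W2). Condition (W3) is possible because each quantity in it has a positive lower bound at $t=0$. By (W1), if $y\in\cO$ and $|y-y'|<\gamma$, then
\begin{equation}\label{eq:near}
\begin{aligned}
f(y)\in B&\ \Longrightarrow\ f_t(y')\in B\ \text{ and }\ |F_t(y')|=|F(y)|,\\
f(y)\in\cO&\ \Longrightarrow\ f_t(y')\in\cO\ \text{ and }\ |G_t(y')|=|G(y)|.
\end{aligned}
\end{equation}
We will construct the conjugacy on the backward orbit
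\[ Z_t:=\bigcup_{n\geq0}f_t^{-n}(z_0). \]

\begin{lemma}\label{lem:Z}
For $t\in W$, the set $Z_t$ lies in $\cO\smallsetminus E$. It contains no point $u(t)$ with $u\in\cP$ and no critical point of $f_t$. Moreover, $f_t(z_0)\notin\overline{Z_t}$.
\end{lemma}

\begin{proof}
The set $E\cup\{u(t)\mid u\in\cP\}$ is mapped into itself by $f_t$, by Lemma~\ref{lem:trap}(b) and \eqref{eq:near}. It omits $z_0$ by (W2), so it misses $Z_t$. It also contains every critical point. Indeed, a critical point in $\cO$ lies in some $\Delta_b$ by (W3), and if $b\notin S^*$, then it equals $u_b(t)$ by Lemma~\ref{lem:local}(a). Finally, $f_t(z_0)\in E$ by \eqref{eq:near} and (W2), and the gap containing this point is an open set missing $Z_t$.
\end{proof}

We say that distinct sections $u,v\in\cP$ \emph{collide} if $u-v$ has a zero in $W$. In that case $\|u-v\|_W<\gamma$, by (W2). If they do not collide, then $|u-v|$ is constant, by (A2); this is the fact underlying the $\lambda$-lemma of \cite{Sil}. The next lemma shows that collisions happen only at scales that $Z_t$ does not reach.

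\begin{lemma}\label{lem:collide}
If $u,v\in\cP$ collide, then $\Db(u(t),\|u-v\|_W)\cap Z_t=\varnothing$ for every $t\in W$.
\end{lemma}

\begin{proof}
Let $C_t$ be the union of $E$ and these disks, taken over all colliding pairs. Each such disk lies in $D(u(0),\gamma)$, so $z_0\notin C_t$. It therefore suffices to show that $f_t(C_t)\subseteq C_t$.

Fix a colliding pair, and put $r:=\|u-v\|_W$ and $D:=\Db(u(t),r)$. If $u(0)\in E$, then $D\subseteq E$. If $f(u(0))\in B$, then $f_t(D)\subseteq B$ by \eqref{eq:near}. We may therefore assume that $u(0)\notin E$ and that $\ff u,\ff v\in\cP$.

\textbf{Case 1}: $u(0)$ lies in no $\Delta_b$. Then $D(u(0),\gamma)$ misses every $\Delta_b$. By \eqref{eq:taylor} and (W3), we have $\ff v-\ff u=\sum_{i=1}^dA_i(v-u)^i$, where each $A_i\in\cA$ has constant absolute value $|Q_i(u(0))|/|G(u(0))|^2>0$. By (A3), the sections $\ff u$ and $\ff v$ collide, and
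\begin{equation}\label{eq:push}
\|\ff u-\ff v\|_W=R_t(u(t),r).
\end{equation}
Hence $f_t(D)\subseteq C_t$.

In the remaining cases, $u(0)\in\Delta_b$ for some $b\notin S^*$. Put $c:=u_b$, and use the notation of Lemma~\ref{lem:local}. Note that $D$ is unchanged if we exchange $u$ and $v$.

\textbf{Case 2}: one of $u-c$ and $v-c$, say $u-c$, has no zero. The functions $A_i(s):=A_i(s,u(s))$ lie in $\cA$, since their denominators are powers of the unit $G_s(u(s))$. For $1\leq i\leq k$ they have no zero, by Lemma~\ref{lem:local}(a). By (A3), the sum $\sum_{i=1}^kA_i(v-u)^i$ has a zero and has norm $R_t(u(t),r)\geq\alpha r^k$. It differs from $\ff v-\ff u$ by an element of norm less than $\alpha r^k$, so the two have the same norm and reduction. Thus $\ff u$ and $\ff v$ collide, and \eqref{eq:push} holds again.

\textbf{Case 3}: both $u-c$ and $v-c$ have zeros. We may assume that $r':=\|u-c\|_W\geq\|v-c\|_W$, so that $r'\geq r$. Then $u$ and $c$ collide, and $\ff c\in\cP$ by \eqref{eq:near}. By Lemma~\ref{lem:local}(b), the sections $\ff u$ and $\ff c$ collide, with $\|\ff u-\ff c\|_W=\alpha(r')^k$, and
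\[ f_t(D)\subseteq f_t\big(\Db(c(t),r')\big)\subseteq\Db\big(\ff c(t),\alpha(r')^k\big)\subseteq C_t.\qedhere \]
\end{proof}

Fix $t\in W$. Let $X\subseteq Z_0$ be a finite set with $z_0\in X$ and $f(X\smallsetminus\{z_0\})\subseteq X$. Let $h:X\to Z_t$ satisfy $h(z_0)=z_0$, and $f_t\circ h=h\circ f$ on $X\smallsetminus\{z_0\}$. The \emph{matched pairs} are the pairs $(x,h(x))$ for $x\in X$ and $(u(0),u(t))$ for $u\in\cP$. We call $h$ a \emph{partial conjugacy} if
\begin{equation}\label{eq:partial}
|h(x)-y'|=|x-y|\quad\text{for all $x\in X$ and all matched pairs $(y,y')$.}
\end{equation}

\begin{lemma}\label{lem:count}
Let $h$ be a partial conjugacy, let $w\in X$, and put $w':=h(w)$. For every matched pair $(y,y')$ and every $0<r\leq1$,
\[ N_0(y,w,r)=N_t(y',w',r). \]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:center}
|F(y)-wG(y)|=|F_t(y')-w'G_t(y')|.
\end{equation}
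Either $|y-y'|<\gamma$, or else $y\in X\smallsetminus\{z_0\}$ and $y'=h(y)$. If $f(y)\in B$, then the first alternative holds, and both sides equal $|F(y)|$ by \eqref{eq:near}. If $f(y)\in\cO$, then $(f(y),f_t(y'))$ is a matched pair, so $|f(y)-w|=|f_t(y')-w'|$. It then remains to see that $|G(y)|=|G_t(y')|$. In the first alternative, this is \eqref{eq:near}. In the second, \eqref{eq:partial} gives $|y-b|=|y'-b|$ for every pole $b\in\cO$. Hence $|G(y)|=|G(y')|$, which equals $|G_t(y')|$ by (W3), since $y'\notin E$. This proves \eqref{eq:center}.

Let $D:=\Db(y,r)$ and $D':=\Db(y',r)$. If $D\cap Z_0$ and $D'\cap Z_t$ are both empty, then $F-wG$ and $F_t-w'G_t$ have no zeros in $D$ and $D'$, respectively, and the lemma reduces to \eqref{eq:center}. So assume that they are not both empty. We claim that
\begin{equation}\label{eq:position}
\max\{r,|y-u_b(0)|\}=\max\{r,|y'-u_b(t)|\}\quad\text{for all }b\in S.
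\end{equation}
The two distances are equal unless $(y,y')$ comes from a section $u$ that collides with $u_b$. In that case, Lemma~\ref{lem:collide} and our assumption force $\|u-u_b\|_W<r$, so both sides equal $r$.

By \eqref{eq:position}, the disks $D$ and $D'$ meet the same disks $\Delta_b$, and $|y-b|=|y'-b|$ whenever they miss $\Delta_b$. There are four cases. In the first three, the disks contain no poles, and $|G(y)|=|G_t(y')|$ by (W3). By Lemma~\ref{lem:norms}(b) and \eqref{eq:center}, it then suffices to show that $R_0(y,r)=R_t(y',r)$.

\textbf{Case 1}: the disks meet no $\Delta_b$. All zeros of $Q_i$ in $\cO$ belong to $S$, so $|Q_i(y)|=|Q_i(y')|=|Q_{i,t}(y')|$. Apply Lemma~\ref{lem:norms}(b).

\textbf{Case 2}: $r\leq\epsilon$, and both disks lie in $\Delta_b$. Our assumption and Lemma~\ref{lem:Z} give $b\notin S^*$. Apply Lemma~\ref{lem:local}(c) and \eqref{eq:position}.

\textbf{Case 3}: $r>\epsilon$, and $D=D'=\Db(b,r)$ for some $b\in S$, with no pole of $f$ in this disk. Then $R_0(b,r)=R_t(b,r)$ by (W3), and these radii do not depend on the choice of center.

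\textbf{Case 4}: $r>\epsilon$, and $D=D'=\Db(b,r)$ for a pole $b$. We must compare $\max_ie_ir^i$ with $\max_ie_i'r^i$, where
\[ e_i:=|F^{[i]}(b)-wG^{[i]}(b)|,\qquad e_i':=|F_t^{[i]}(b)-w'G_t^{[i]}(b)|. \]
Both maxima exceed $\epsilon^d$, by Lemma~\ref{lem:norms}(a). So it suffices to show that $\max\{\epsilon^d,e_i\}=\max\{\epsilon^d,e_i'\}$ for each $i$. By (W1), we may replace $F_t,G_t$ by $F,G$ in $e_i'$. If $G^{[i]}(b)=0$, or if $q:=F^{[i]}(b)/G^{[i]}(b)$ lies outside $\cO$, then $e_i=e_i'$. Otherwise $q\in S$, and
\[ e_i=|G^{[i]}(b)|\,|w-q|,\qquad e_i'=|G^{[i]}(b)|\,|w'-q|. \]
Now $|w-u_q(0)|=|w'-u_q(t)|$ and $\|u_q-q\|_W<\epsilon^d$. Hence $|w-q|$ and $|w'-q|$ are equal or are both less than $\epsilon^d$. Since $|G^{[i]}(b)|\leq1$, the proof is complete.
\end{proof}

\begin{lemma}\label{lem:onepoint}
Let $h:X\to Z_t$ be a partial conjugacy, and let $x\in Z_0\smallsetminus X$ satisfy $w:=f(x)\in X$. Then $h$ extends to a partial conjugacy on $X\cup\{x\}$.
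\end{lemma}

\begin{proof}
We need $x'\in f_t^{-1}(h(w))$ with $|x'-y'|=|x-y|$ for all matched pairs $(y,y')$. There are only finitely many candidates for $x'$, so it suffices to meet this requirement for an arbitrary finite nonempty set $Y$ of matched pairs.

Let $r:=\min_{(y,y')\in Y}|x-y|$, which is positive by Lemma~\ref{lem:Z}. Choose a maximal list $(y_1,y_1'),\dots,(y_\ell,y_\ell')$ in $Y$ with $|x-y_j|=r$ for all $j$, and $|y_i-y_j|=r$ for $i\neq j$. For each $j$ and each $(y,y')\in Y$,
\begin{equation}\label{eq:fuzz}
\text{$|y_j-y|$ and $|y_j'-y'|$ are equal, or are both less than $r$.}
\end{equation}
Indeed, they can differ only if the two pairs come from colliding sections $u$ and $v$. In that case, Lemma~\ref{lem:collide} at the parameter $0$ gives $\|u-v\|_W<|x-y_j|=r$.

In particular, $|y_i'-y_j'|=r$ for $i\neq j$. Set
\[ V:=\Db(y_1,r)\smallsetminus\bigcup_jD(y_j,r),\qquad V':=\Db(y_1',r)\smallsetminus\bigcup_jD(y_j',r). \]
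By Lemmas~\ref{lem:norms}(a) and~\ref{lem:count}, the number of $f$-preimages of $w$ in $V$ equals the number of $f_t$-preimages of $h(w)$ in $V'$. Since $x\in V$, there is such a preimage $x'\in V'$.

Let $(y,y')\in Y$. If $|x-y|>r$, then \eqref{eq:fuzz} gives
\[ |x-y|=|y_1-y|=|y_1'-y'|=|x'-y'|. \]
Otherwise $y\in D(y_j,r)$ for some $j$, by maximality. Then $y'\in D(y_j',r)$ by \eqref{eq:fuzz}, and so $|x'-y'|=r=|x-y|$.
\end{proof}

\section{Proof of Theorem~\ref{MAIN}}\label{sec:main}

We first prove the criterion. Step~1 constructs $h_t$ on $Z_0$, Step~2 passes to the Julia sets, and Step~3 verifies the remaining parts of Definition~\ref{def:stable}.

\begin{proof}[Proof of Theorem~\ref{CRIT}]
\textbf{Step 1}. List $Z_0=\{z_0,z_1,\dots\}$ so that $f(z_n)$ precedes $z_n$ for each $n\geq1$. By (W2), setting $h_t(z_0):=z_0$ defines a partial conjugacy for every $t\in W$. Suppose that we have partial conjugacies $h_t$ on $\{z_0,\dots,z_{n-1}\}$, continuous in $t$, with $h_0$ the identity. Put $x:=z_n$. Call $x'$ \emph{admissible at $t$} if setting $h_t(x):=x'$ gives a partial conjugacy. Admissible points exist for every $t$ by Lemma~\ref{lem:onepoint}, and $x$ is admissible at $0$. We must choose them continuously.

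Let $\cY$ consist of $\cP$ and the functions $t\mapsto h_t(z_j)$ for $j<n$. By (A1), this family is equicontinuous at every point of $W$. Let $r:=\inf_{y\in\cY}|x-y(0)|$.

If $r=0$, then any admissible choice $x'(t)$ is a uniform limit of members of $\cY$, because $|x'(t)-y(t)|=|x-y(0)|$. It is therefore continuous, and $x'(0)=x$.

If $r>0$, let $x'$ be admissible at some $s\in W$. By Lemma~\ref{lem:Z}, it is a simple root of $F_s-h_s(f(x))G_s$. It thus extends to a continuous root $x'(t)$ of $F_t-h_t(f(x))G_t$ near $s$. For $t$ close to $s$, we have $|x'(t)-x'|<r$, and $|y(t)-y(s)|<r$ for all $y\in\cY$. Hence $|x'(t)-y(t)|=|x'-y(s)|$, so $x'(t)$ is admissible at $t$. Every open cover of an ultrametric space is refined by a partition into open sets. We may therefore patch these local choices, using near $0$ the one through $x$.

By induction, we obtain isometries $h_t:Z_0\to Z_t$ that fix $z_0$ and satisfy $f_t\circ h_t=h_t\circ f$ away from $z_0$. Each point of $Z_0$ has $d$ distinct preimages, so $h_t$ maps $f^{-1}(w)$ onto $f_t^{-1}(h_t(w))$ for every $w\in Z_0$. Thus $h_t$ is surjective.

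\medskip

\textbf{Step 2}. By Lemma~\ref{lem:extend}, $h_t$ extends to a kernel-preserving homeomorphism $\overline{Z_0}\to\overline{Z_t}$. By continuity, $f_t\circ h_t=h_t\circ f$ on $\overline{Z_0}\smallsetminus\{z_0\}$. We identify the Julia sets by minimality, as in \cite[Section~6, Step~5]{BL}.

Since $f_t$ is open, we have $f_t^{-1}(\overline{Z_t})\subseteq\overline{Z_t}$. By (F3) and Lemma~\ref{lem:Z}, it follows that $\cJ_t\subseteq\overline{Z_t}\smallsetminus\{z_0\}$. Suppose that $f_t(\xi)\in h_t(\cJ_0)$. Then $\xi\in\overline{Z_t}\smallsetminus\{z_0\}$, so $\xi=h_t(\zeta)$ with $h_t(f(\zeta))=f_t(\xi)$. Hence $f(\zeta)\in\cJ_0$, and so $\zeta\in\cJ_0$. Thus the compact set $h_t(\cJ_0)$ is backward invariant under $f_t$. By symmetry, $h_t^{-1}(\cJ_t)$ is backward invariant under $f$. Since $h_t$ preserves diameters, (F2) shows that neither is a finite set of type~I points. Applying (F3) to both sets gives $h_t(\cJ_0)=\cJ_t$.

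\medskip

\textbf{Step 3}. On $\DbB(0,1)$, the spherical kernel of the original coordinate is
\begin{equation}\label{eq:original}
\frac{|\beta|\,\|\zeta,\xi\|}{\max\{1,|\beta|\,\|z\|_\zeta\}\max\{1,|\beta|\,\|z\|_\xi\}}.
\end{equation}
Because $0\in S$, condition \eqref{eq:partial} shows that $h_t$ preserves $\max\{\epsilon,\|z\|_\zeta\}$ on $Z_0$, and hence on $\overline{Z_0}$. Since $\epsilon<|\beta|^{-1}$, it preserves \eqref{eq:original}.

Finally, fix $\zeta\in\cJ_0$, $s\in W$, and $\tau>\diam(\zeta)$. Choose $x\in Z_0$ with $\|z-x\|_\zeta<\tau$. For $t$ near $s$, both $h_t(\zeta)$ and $h_s(\zeta)$ lie in $\DB(h_s(x),\tau)$, and both have diameter $\diam(\zeta)$. For any $a\in\cO$, the values of $\|z-a\|$ at these two points are therefore equal, or else both lie in $[\diam(\zeta),\tau)$. Letting $\tau$ decrease to $\diam(\zeta)$ shows that $t\mapsto h_t(\zeta)$ is continuous at $s$.
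\end{proof}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
\textbf{(a)}. Stability is an open condition, since at $s'\in W$ we may use the maps $h_t\circ h_{s'}^{-1}$. For density, let $V\subseteq\Lambda$ be open and nonempty. After shrinking $V$ and changing coordinate as in Section~\ref{sec:passive}, we may assume \eqref{eq:normal} on $V$.

Consider a polynomial $P_t(z)$ with analytic coefficients, not all identically zero on $V$. Restrict to an open set where its degree is maximal, and then to a neighborhood of a parameter where the number of distinct roots is maximal. There the roots have constant multiplicities. They are also analytic, since a root of multiplicity $k$ is a simple root of $P_t^{(k-1)}$. Apply this in turn to $G_t$, to each $Q_{i,t}$, and to $G_t^{[i]}(b(t))z-F_t^{[i]}(b(t))$ for each $i$ and each root $b(t)$ of $G_t$, skipping any polynomial that vanishes identically. We obtain a polydisk $W\subseteq V$ and $b_1,\dots,b_\ell\in\cA$, including the constant $0$, with
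\[ S(f_t)\subseteq\{b_1(t),\dots,b_\ell(t)\}\quad\text{for all } t\in W. \]
The critical points in $\cO$ are given by functions $b_j$ along which the local degree is constant.

Now treat $b_1,\dots,b_\ell$ successively. If $f_t^n(b_j(t))\in B$ for some $t\in W$ and some $n$, replace $W$ by a smaller polydisk on which this holds everywhere. Then $b_j(t)$ is safe for $f_t$, for all $t\in W$. If there are no such $t$ and $n$, then $b_j$ is passive at every point of $W$, by \eqref{eq:montel}. In view of Lemma~\ref{lem:trap}(c), conditions (P1) and (P2) hold at every parameter of the final polydisk whose Julia set is infinite. So the family is $J$-stable throughout that polydisk.

\medskip

\textbf{(b)}. Under the stated hypothesis, all critical points are safe, so (P1) holds. Each point of $S$ is safe or lies in the Julia set. In the latter case, it is a limit of safe points, by Lemma~\ref{lem:gaps}. Thus (P2) follows from Lemma~\ref{lem:trap}(c), and Theorem~\ref{CRIT} applies. It remains to check the three listed cases.

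Bounded contraction clearly excludes Julia critical points. Moreover, \cite[Lemmas~5.1, 5.3, and 5.4]{BL} provide a set $\Omega$, containing all type~I points within some fixed positive distance of $\cJ_f$, such that $f^{-1}(\Omega)\subseteq\Omega$ and $\bigcap_nf^{-n}(\Omega)\subseteq\cJ_f$. The orbit of a type~I Fatou point therefore eventually stays outside $\Omega$, so the point is safe.

Suppose next that $f$ has no wandering domains. By Rivera-Letelier's classification \cite[Chapter~9]{Ben19}, a type~I Fatou orbit either converges to an attracting cycle or enters a cycle of components with finitely many boundary points, all of type~II. In the first case it is safe. In the second, the arc from a point $y$ of these components to any $\zeta\in\cJ_f$ contains one of the boundary points $\xi$. Hence $\|y,\zeta\|\geq\|\xi,\xi\|$, and the orbit is again safe.

Finally, a map in $\overline{\mathbb{Q}}_p(z)$ with no Julia critical points has no wandering domains, by Benedetto's theorem \cite[Theorem~1.2]{Ben00}; see also \cite[Chapter~11]{Ben19}.
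\end{proof}

\section{Proof of Theorem~\ref{TAME}}\label{sec:tame}

Assume now that $p=0$ or $p>d$. Part~(a) rests on a first-entry argument, in the spirit of the modulus estimates of Branner and Hubbard \cite{BH}. We say that $\xi$ lies \emph{above} $\zeta$ if $\xi\in[\zeta,\infty]$. We write $\ell$ for hyperbolic length, so that such a segment $[\zeta,\xi]$ has length $\log(\diam(\xi)/\diam(\zeta))$. Any segment can be cut into finitely many pieces, on each of which a given rational map multiplies lengths by its local degree \cite[Chapter~9]{BR}.

\begin{proof}[Proof of Theorem~\ref{TAME}(a)]
One implication is clear. For the other, suppose that $\cJ_f$ contains no critical point. Normalize as in Section~\ref{sec:passive}, with $f(\infty)=\infty$. Let $\Sigma$ be the union of the arcs $[c,\infty]$, over all critical points and poles $c$.

Any point outside $\Sigma$ lies in an open disk missing $\Sigma$. On such a disk, $f$ is injective and scales distances by a constant. Indeed, its degree $k\leq d$ on the disk satisfies $|k|=1$, so $f'$ has $k-1$ zeros there. Since $f$ has $d$ zeros in $\cO$, it follows that $\zeta(0,1)\in\Sigma$.

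The set $\Sigma_n:=\bigcup_{j=0}^nf^j(\Sigma)$ is connected and contains $\infty$, so it contains everything above any of its points. Let $\cH$ be the complement of the union of the gaps. Then $f^{-1}(\cH)\subseteq\cH$, by Lemma~\ref{lem:gaps}. The endpoints of $\Sigma$ lie in gaps, so $T:=\Sigma\cap\cH$ has finite total length $L$. Put $\delta:=R_*e^{-(d+1)L}$. We claim that
\begin{equation}\label{eq:claim}
\text{if $\xi\in\Sigma_N$ lies above a Julia point, then $\diam(\xi)\geq\delta$.}
\end{equation}

We may assume that $\xi$ lies below $\zeta_*:=\zeta(a_*,R_*)$. Then $I:=[\xi,\zeta_*]$ is contained in $\cH\cap\Sigma_N$. Divide it into the intervals $I_0:=I\cap\Sigma\subseteq T$ and $I_n:=I\cap(\Sigma_n\smallsetminus\Sigma_{n-1})$ for $1\leq n\leq N$. For $n\geq1$, let $T_n:=T\cap f^{-n}(I_n)$, so that $f^n(T_n)=I_n$. If $\theta\in T_n$, then $f^j(\theta)\notin\Sigma$ for $1\leq j\leq n$, and so $f^n$ has local degree at most $d$ at $\theta$. Hence $\ell(I_n)\leq d\,\ell(T_n)$.

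The sets $T_n$ are disjoint. Suppose instead that $\theta\in T_n\cap T_m$ with $1\leq n<m$. Then $f^m(\theta)$ lies strictly below $f^n(\theta)$, and the orbit between them avoids $\Sigma$. So $f^{m-n}$ scales distances by a constant less than $1$ on some open disk containing $f^n(\theta)$, and it maps this disk into itself. This is impossible, because the disk contains a Julia point. Therefore $\ell(I)\leq L+dL$, which proves \eqref{eq:claim}.

Now let $\zeta\in\cJ_f$ and $n\geq1$, and put $\lambda:=(f^n)^\natural(\zeta)$. Let $\xi$ be the lowest point of $[\zeta,\zeta(0,1)]$ such that $f^j(\xi)\in\Sigma$ for some $0\leq j\leq n$. Each point of $[\zeta,\xi)$ lies in an open disk on which $f^n$ scales distances by $\lambda$. By continuity, or directly if $\xi=\zeta$, the point $f^n(\xi)$ lies above $f^n(\zeta)$ and has diameter $\lambda\diam(\xi)\leq\lambda$. It also lies in $\Sigma_n$, so \eqref{eq:claim} gives $\lambda\geq\delta$.
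\end{proof}

\begin{proof}[Proof of Theorem~\ref{TAME}(b)]
The conclusion is an open condition on $s$. By the proof of Theorem~\ref{MAIN}(a), it suffices to prove it at $s=0$ in the setting of Section~\ref{sec:tech}, with $W=\cO^m$. We use the theorem that a finite \'etale Galois cover of a closed disk, of degree invertible in the residue field, is trivial \cite[Section~6.3]{Ber}. Since $|d!|=1$, passing to Galois closures shows that every finite \'etale cover of degree $d$ is trivial.

Let $x\in Z_0$, with $f^n(x)=z_0$. By Lemma~\ref{lem:Z} and the implicit function theorem, there is a unique power series $\hat x(t)$ with $\hat x(0)=x$ and $f_t^n(\hat x(t))=z_0$. We show by induction on $n$ that its coefficients lie in $\cO$. Let $n\geq 1$ and $w:=f(x)$. By induction, $\hat w(t)$ converges and lies in $Z_t$ for $|t|<1$. Fix $e\in\cO^m$ and $\theta\in|\Cv^\times|$ with $\theta<1$. By Lemma~\ref{lem:Z}, the equation
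\[ F_{\lambda e}(z)=\hat w(\lambda e)\,G_{\lambda e}(z) \]
defines a finite \'etale cover of degree $d$ of the disk $|\lambda|\leq\theta$. This cover is trivial, so $\hat x(\lambda e)$ converges on the disk and takes values in $\cO$. Letting $\theta\to1$, we find that each homogeneous part of $\hat x$ is bounded by $1$ at every $e\in\cO^m$. This completes the induction.

Suppose that $\hat x(t)=\hat y(t)$ for some $|t|<1$. Since $z_0$ is not periodic under $f_t$, both series pass through a simple root of the same equation $f_t^n(z)=z_0$. They agree near $t$, and hence $x=y$. So for $x\neq y$, property (A2) on smaller polydisks bounds all coefficients of $\hat x-\hat y$ by $|x-y|$. Thus $x\mapsto\hat x$ extends to the closure $Z^*$ of $Z_0$ in $\cO$. Setting $\sigma_t(x):=\hat x(t)-x$, we have for $x,y\in Z^*$ and $|s|,|t|<1$ that
\[ |\sigma_t(x)-\sigma_t(y)|\leq|t|\,|x-y|,\qquad |\sigma_t(x)-\sigma_s(x)|\leq|t-s|. \]

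Define a retraction $\pi:\cO\to Z^*$ as follows. The disks $D(x,r_x)$, where $r_x>0$ is the distance from $x$ to $Z^*$, partition $\cO\smallsetminus Z^*$. Send each of them to one point of $Z^*$ at distance less than $2r_x$. Two points $x,y$ that are not in a common such disk satisfy $|x-y|\geq\max\{r_x,r_y\}$, so $\pi$ is $2$-Lipschitz. For $|t|<\min\{1/2,|\beta|^{-1}\}$, put
\[ h_t(x):=x+\sigma_t(\pi(x))\quad\text{for }x\in\cO. \]
This is the identity plus a strict contraction, so it is an isometry of $\cO$ onto itself. It is analytic in $t$. By Lemma~\ref{lem:extend}, it extends to a homeomorphism of $\DbB(0,1)$, which fixes $\zeta(0,1)$. We extend it by the identity to $\PB$.

Since $|h_t(x)-x|<|\beta|^{-1}$, the map $h_t$ also preserves the kernel of the original coordinate. For $a\in\cO$, the values of $\|z-a\|$ at $h_t(\zeta)$ and $h_s(\zeta)$ differ by at most $|t-s|$ when $\zeta\in\cO$, and hence when $\zeta\in\DbB(0,1)$. This gives joint continuity. Finally, on $Z_0$ the map $h_t(x)=\hat x(t)$ fixes $z_0$, and away from $z_0$ it conjugates $f$ to $f_t$. The end of Step~1 and Step~2 in Section~\ref{sec:main} now show that it conjugates $f|_{\cJ_0}$ to $f_t|_{\cJ_t}$.
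\end{proof}

\section{Examples}\label{sec:ex}

Let $\Cv=\Cp$. Both examples use the family
\[ \phi_a(z):=(1-a)z^{p+1}+az^p, \]
in which Benedetto \cite{Ben06} constructed wandering domains. Fix $a_0\in\overline{\mathbb{Q}}_p$ with $1<|a_0|<|p|^{1-p}$. Put $f:=\phi_{a_0}$ and $R:=|a_0|^{-1/(p-1)}$, so that $|p|<R<1$.

\begin{example}\label{ex1}
We show that $f$ is $J$-stable in $\Rat_{p+1}(\Cp)$, although no map near $f$ has bounded contraction.

For $|x|<1$ we have $|f(x)|=|a_0||x|^p$, so $D(0,R)$ is attracted to $0$. The critical points are $0$, $\infty$, and one point of absolute value $|p|$. All of them lie in the Fatou set, so $f$ is $J$-stable by Theorem~\ref{MAIN}(b).

The fixed point $x_0:=1$ is repelling. Newton polygons give points $x_n\in\cJ_f$ with $f(x_n)=x_{n-1}$ and $|x_n|=R^{1-p^{-n}}$. Since $|f'(x)|=|f(x)|$ for $|p|<|x|<1$, we obtain
\[ (f^n)^\natural(x_n)=|x_0x_1\cdots x_{n-1}|\longrightarrow0. \]
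For $g$ near $f$, the conjugacy $h_g$ is an isometry on the type~I Julia set, which has no isolated points. Hence $(g^n)^\natural(h_g(x_n))=(f^n)^\natural(x_n)$, and $g$ also violates \eqref{eq:bc}.
\end{example}

\begin{example}\label{ex2}
For the same map $f$, the two additional properties in the conclusion of \cite[Theorem~1.1]{BL} mentioned in the introduction both fail.

The proof of the main theorem of \cite{Ben06} produces, in any neighborhood of $a_0$, a convergent sequence of parameters $a_i\to a$ and a point $x\in\Cp$ with the following properties. Under each $\phi_{a_i}$, the point $x$ eventually maps to the repelling fixed point $1$. Under $\phi_a$, it lies in a wandering disk $U$, whose itinerary between $\DB(0,1)$ and $\DB(1,1)$ is not eventually periodic.

Suppose that there were conjugacies $h_g:\cJ_f\to\cJ_g$ that are jointly continuous in $(g,\zeta)$ for $g$ near $f$. Write $x=h_{\phi_{a_i}}(\zeta_i)$, and let $\zeta$ be a cluster point of $\{\zeta_i\}$ in the compact set $\cJ_f$. Then $x=h_{\phi_a}(\zeta)$ lies in the Julia set of $\phi_a$, a contradiction.

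Suppose next that some conjugacy $\cJ_f\to\cJ_{\phi_a}$ extended to a homeomorphism $h$ of $\PB$. The filled Julia set of $\phi_a$ lies in $\DB(0,1)\cup\DB(1,1)$ and contains the connected set $\overline U$. The boundary point of $U$ therefore has the same itinerary as $U$, so it is not preperiodic. Then $h^{-1}(U)$ is a Fatou component of $f$ whose only boundary point is not preperiodic, and so it is a wandering domain. This contradicts \cite[Theorem~1.2]{Ben00}.
\end{example}

\end{document}
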